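\documentclass[11pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand\defn[1]{{\bf #1}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Der}{\operatorname{Der}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\ks}{\operatorname{ks}}
\newcommand{\Cer}{\operatorname{Cer}}
\newcommand{\rat}{\mathrm{rat}}
\newcommand{\alg}{\mathrm{alg}}

\title{The Ceresa cycle and its external powers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

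\begin{abstract}
We study how many times the Ceresa cycle $C-C^-$ must be multiplied by
itself before it vanishes. For a very general complex curve of genus
$g\ge3$, we prove that its $(g-2)$-nd external power is nonzero modulo
algebraic equivalence, with rational coefficients. The same holds for
the modified diagonal in $C^3$. Modulo rational equivalence, we obtain
a bound for every curve in terms of its number of moduli.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

The Ceresa cycle $C-C^-$ in the Jacobian of a curve $C$ is one of the
basic examples of a homologically trivial cycle. Ceresa \cite{Ceresa}
proved that it is not algebraically trivial when $C$ is very general of
genus $g\ge3$. Its close relative, the modified diagonal of Gross and
Schoen \cite{GrossSchoen}, is a $1$-cycle on the threefold $C^3$.

Voevodsky \cite{Voevodsky} and Voisin \cite{Voisin96} proved that, with
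rational coefficients, an algebraically trivial cycle $Z$ has an
external power $Z\times\dots\times Z$ which is rationally trivial.
Voevodsky conjectured the same for every numerically trivial cycle.
For the Ceresa cycle this is a theorem of Kahn and Sebastian
\cite{KahnSebastian}, based on Kimura's finite dimensionality
\cite{Kimura}; see also \cite{Sebastian}.

This raises the question of which power is the first to vanish. The
exponent supplied by Kimura's theory grows with $g$, whereas Ceresa's
theorem leaves open the possibility that the square of $C-C^-$ is
always algebraically trivial.

In this paper, we show that the exponent grows at least linearly. For a
very general curve, the $(g-2)$-nd external power of the Ceresa cycle is
not algebraically trivial (Theorem~\ref{thm:main}).

We first recall how absolute differential forms are integrated over
cycles. Such an integral is always invariant under rational equivalence.
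It is invariant under algebraic equivalence if the form is annihilated
by the differentials of the ground field.

Next, we fix a base point free pencil of differentials on $C$. The first
order deformations to which the pencil lifts form a space of dimension
$g-2$. We attach to the pencil a determinant of size $g-2$ whose entries
are cohomology classes on the $(g-2)$-nd power of the Jacobian. Its
integral over the power of $C$ is nonzero by the base point free pencil
trick. It is annihilated by the differentials of the ground field by
Max Noether's theorem.

Detecting cycles by differential forms goes back to Mumford
\cite{Mumford}. Invariants modulo algebraic equivalence were developed
by Voisin \cite{Voisin14}, and Proposition~\ref{prop:criterion} is a dual
form of her idea. Lemma~\ref{lem:adjoint} is the adjoint formula of
Collino and Pirola \cite{CollinoPirola}, who used it to study the Ceresa
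cycle itself. Pirola and Zucconi \cite{PirolaZucconi} applied it to
special families of curves. We include proofs of both statements. The new
ingredient is the determinant class and its annihilation property,
Proposition~\ref{prop:socle}.

We mention two other related lines of work.Fakhruddin \cite{Fakhruddin}, Ikeda \cite{Ikeda} and Voisin
\cite{Voisin14} study the deeper parts of the Beauville decomposition on a
single Jacobian. Rosenschon and Saito \cite{RosenschonSaito} prove that
certain external products are nonzero modulo rational equivalence,
using a genericity assumption on one factor relative to the other. In our
situation all the factors are the same cycle.

Our result is a lower bound. We do not determine the exponent exactly,
and a linear upper bound remains conditional on Beilinson's conjectures.
This is discussed in the last section.

\section{Cycles and their exponents}

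All cycles have rational coefficients. Thus ``trivial'' means that a
nonzero multiple is trivial in the integral sense. The $k$-th external
power of a cycle $Z$ on $X$ is the cycle $Z^{\times k}$ on $X^k$.

\begin{definition}
The \defn{exponents} $e_\rat(Z)$ and $e_\alg(Z)$ are the least integers
$k\ge1$ for which $Z^{\times k}$ is rationally, respectively
algebraically, trivial. They are infinite if there is no such $k$.
\end{definition}

One has $e_\alg\le e_\rat$. If one power is trivial, so are all the
higher ones. Neither exponent increases under a proper pushforward.

Let $C$ be a smooth projective complex curve of genus $g\ge2$ with a
point $o$, and let $\iota:C\to J$ be the embedding in the Jacobian with
$\iota(o)=0$. We write $[n]$ for multiplication by $n$ on $J$.

\begin{definition}
For a finitely supported family $a=(a_n)_{n\in\bZ}$ of rational numbers,
we set
\[
Z_a=\sum_n a_n\,[n]_*\iota_*[C],\qquad \mu(a)=\sum_n a_nn^3.
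\]
We call $\mu(a)$ the \defn{third moment}.
\end{definition}

\begin{example}\label{ex:cycles}\quad
\begin{enumerate}
\item The \defn{Ceresa cycle} is
$\Cer(C)=\iota_*[C]-[-1]_*\iota_*[C]$. Its third moment is~$2$.
\item For a nonempty $I\subset\{1,2,3\}$, let $\Delta_I\subset C^3$ be
the curve on which the coordinates in $I$ are equal and the others are
$o$. The \defn{modified diagonal} is
$\Gamma(C)=\sum_I(-1)^{3-|I|}\Delta_I$. Its pushforward under the sum map
$C^3\to J$ is $Z_a$ with $(a_1,a_2,a_3)=(3,-3,1)$. The third moment is
$3-24+27=6$.
\end{enumerate}
\end{example}

Modulo algebraic equivalence, these cycles do not depend on $o$.

\begin{definition}
The \defn{number of moduli} $d(C)$ is the transcendence degree over
$\bQ$ of the residue field of the point $[C]$ of $M_{g,\bQ}$. The curve is
\defn{very general} if $d(C)=3g-3$.
\end{definition}

The very general curves form the complement of countably many proper
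subvarieties of $M_g(\bC)$. For $g\ge3$ they are not hyperelliptic.

\begin{remark}\label{rem:descent}
Suppose that $X$ and $Z$ are defined over an algebraically closed subfield
$K\subset\bC$. If $Z$ is rationally or algebraically trivial over $\bC$,
then it is so over $K$. Indeed, one spreads the equivalence out over a
$K$-variety and restricts it to a general $K$-point. We may therefore
compute exponents over $K$.
\end{remark}

\section{Forms and algebraic equivalence}

From now on, $K$ is an algebraically closed field of finite
transcendence degree $m$ over $\bQ$, and varieties are smooth, projective
and connected over $K$. We put $\Omega^p=\bigwedge^p\Omega^1_{K/\bQ}$.
The space $\Omega^1$ has dimension $m$ and is dual to $\Der K$.

The sheaf of absolute differentials on $X$ fits into the exact sequence
\begin{equation}\label{eq:absolute}
0\to\Omega^1\otimes_K\cO_X\to\Omega^1_{X/\bQ}\to\Omega^1_{X/K}\to0.
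\end{equation}
We set $\cH^{p,q}(X)=H^q(X,\Omega^p_{X/\bQ})$. These groups form a graded
commutative algebra over $\Omega^\bullet$. The symbol $\pm$ will always
denote a sign depending only on degrees and dimensions.

The field $K$ is a filtered union of smooth $\bQ$-algebras with \'etale
transition maps. Hence $\cH(X)$ is the direct limit of the Hodge
cohomology of the total spaces of models of $X$ over these algebras. It
inherits the standard operations of Hodge cohomology of smooth varieties
(see, for example, \cite{CR}): pullbacks, proper pushforwards satisfying the
projection formula, and classes $[Z]\in\cH^{c,c}(X)$ of cycles of
codimension $c$. Cycle classes depend only on rational equivalence
classes, and they are compatible with products, pullbacks and
pushforwards.

If $\dim X=n$, the pushforward to the point
\[
\int_X:\cH^{p+n,n}(X)\to\Omega^p
\]
is, up to sign, induced by the quotient map
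$\Omega^{p+n}_{X/\bQ}\to\Omega^p\otimes\omega_X$ coming from
\eqref{eq:absolute}, followed by the trace $H^n(X,\omega_X)\to K$.

\begin{definition}
Let $Z$ be a cycle of dimension $k$ on $X$ and let
$\Phi\in\cH^{m+k,k}(X)$. The \defn{integral} of $\Phi$ over $Z$ is
\[
\int_Z\Phi=\int_X[Z]\cdot\Phi\ \in\ \Omega^m.
\]
\end{definition}

It vanishes if $Z$ is rationally trivial. If $f:Y\to X$ is a morphism
and $\dim Y=k$, the projection formula gives
\begin{equation}\label{eq:projection}
\int_{f_*[Y]}\Phi=\pm\int_Yf^*\Phi.
\end{equation}

\begin{proposition}[cf. \cite{Voisin14}]\label{prop:criterion}
Assume that $\alpha\cdot\Phi=0$ in $\cH^{m+k+1,k}(X)$ for every
$\alpha\in\Omega^1$. Then $\int_Z\Phi=0$ for every algebraically trivial
cycle $Z$ of dimension $k$.
\end{proposition}

\begin{proof}
It suffices to treat $Z=\gamma_{t_1}-\gamma_{t_0}$, where $T$ is a curve,
$\gamma$ is a cycle of dimension $k+1$ on $T\times X$, and $\gamma_t$ is
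its fiber over $t\in T(K)$. Set
\[
\phi=p_{T*}\big([\gamma]\cdot p_X^*\Phi\big)\in H^0(T,\Omega^m_{T/\bQ}).
\]
By the projection formula, $\int_{\gamma_t}\Phi=\pm t^*\phi$, and
$\alpha\wedge\phi=0$ for all $\alpha\in\Omega^1$.

Since $T$ is a curve, \eqref{eq:absolute} gives an exact sequence
\[
0\to\Omega^m\otimes\cO_T\to\Omega^m_{T/\bQ}\to
\Omega^{m-1}\otimes\omega_T\to0
\]
and an identification $\Omega^{m+1}_{T/\bQ}=\Omega^m\otimes\omega_T$.
Let $\bar\phi\in\Omega^{m-1}\otimes H^0(\omega_T)$ be the image of $\phi$.
Then $\alpha\wedge\bar\phi=0$ for all $\alpha$. The pairing
$\Omega^1\times\Omega^{m-1}\to\Omega^m$ is perfect, so $\bar\phi=0$.
Thus $\phi$ lies in $\Omega^m\otimes H^0(\cO_T)=\Omega^m$, and $t^*\phi$
does not depend on $t$.
\end{proof}

We will construct our forms along a subspace of the derivations of $K$.

\begin{definition}
Let $U\subset\Der K$ be a subspace of dimension $k$, and let
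$N\subset\Omega^1$ be its annihilator. The sheaf of
\defn{differentials along $U$} is
$\Omega^U_X=\Omega^1_{X/\bQ}/(N\otimes\cO_X)$. It fits into
\begin{equation}\label{eq:alongU}
0\to U^*\otimes\cO_X\to\Omega^U_X\to\Omega^1_{X/K}\to0.
\end{equation}
We set $\cH_U^{p,q}(X)=H^q(X,\bigwedge^p\Omega^U_X)$.
\end{definition}

These groups form an algebra over $\bigwedge^\bullet U^*$ and have
pullbacks. The quotient map and the trace define
$\int_X:\cH_U^{p+n,n}(X)\to\bigwedge^pU^*$ as before. The trace is
compatible with the K\"unneth isomorphism, so
\begin{equation}\label{eq:fubini}
\int_{X\times Y}p_X^*\phi\cdot p_Y^*\psi
=\pm\Big(\int_X\phi\Big)\wedge\Big(\int_Y\psi\Big).
\end{equation}

\begin{lemma}\label{lem:beta}
Let $\beta$ be a generator of the line $\bigwedge^{m-k}N$. Multiplication
by $\beta$ defines maps $\cH_U^{p,q}(X)\to\cH^{p+m-k,q}(X)$ with the
following properties.
\begin{enumerate}
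\item They commute with pullbacks and, up to sign, with $\int_X$.
\item The map $\bigwedge^kU^*\to\Omega^m$ is an isomorphism.
\item If $U^*\cdot\Theta=0$, then $\Omega^1\cdot(\beta\Theta)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The algebra $\bigwedge^\bullet\Omega^U_X$ is the quotient of
$\Omega^\bullet_{X/\bQ}$ by the ideal generated by $N$, and $\beta$
annihilates this ideal. So the maps are induced by maps of sheaves, and
(1) and (2) follow from the definitions. For (3), note that
$\alpha\cdot(\beta\Theta)=\pm\beta(\bar\alpha\cdot\Theta)$, where
$\bar\alpha\in U^*$ is the image of $\alpha\in\Omega^1$.
\end{proof}

\section{Pencils of differentials}

Let $(C,o)$ be defined over $K$. We put $V=H^0(C,\omega_C)$ and identify
$V^*$ with $H^1(C,\cO_C)$ by Serre duality. A class $e\in H^1(C,T_C)$ gives
a map $V\to V^*$, $\omega\mapsto e\omega$, by cup product. It is symmetric:
\begin{equation}\label{eq:symmetric}
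\langle e\omega,\omega'\rangle=\langle e,\omega\omega'\rangle
=\langle e\omega',\omega\rangle,
\end{equation}
where the middle term is the Serre pairing with $H^0(\omega_C^2)$.

The class of the extension \eqref{eq:absolute} for $C$ is the
Kodaira--Spencer map
\[
\ks:\Der K\to H^1(C,T_C).
\]
It is the differential of the classifying map to the moduli stack. Since
the characteristic is zero, its rank is $d(C)$.

The canonical system has no base points. We may therefore fix
$\xi,\eta\in V$ without common zeros. Let $W\subset V$ be their span, and
let $W^\perp\subset V^*$ be its annihilator.

\begin{definition}
The space of \defn{deformations preserving $W$} is
\[
U_W=\{e\in H^1(C,T_C):\ e\xi=e\eta=0\}.
\]
\end{definition}

\begin{lemma}\label{lem:pencil}
The connecting map of the exact sequence
\begin{equation}\label{eq:pencil}
0\to T_C\xrightarrow{\ v\mapsto(\xi(v),\,\eta(v))\ }\cO_C^{\oplus2}
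\xrightarrow{\ (f,h)\mapsto f\eta-h\xi\ }\omega_C\to0
\end{equation}
induces an isomorphism $\partial:V/W\to U_W$. In particular,
$\dim U_W=g-2$. Moreover, $eV\subset W^\perp$ for every $e\in U_W$.
\end{lemma}

\begin{proof}
The sequence is exact because $\xi$ and $\eta$ have no common zeros. In
its cohomology sequence, the image of $H^0(\cO_C)^{\oplus2}$ is $W$, and the
kernel of $H^1(T_C)\to H^1(\cO_C)^{\oplus2}$ is $U_W$. The last assertion
follows from \eqref{eq:symmetric}.
\end{proof}

For the rest of this section and the next one, we fix a subspace
$U\subset\Der K$ of dimension $k\ge1$ which $\ks$ maps injectively into
$U_W$. We identify $U$ with its image. Let $e_1,\dots,e_k$ be a basis of
$U$, and let $\alpha_1,\dots,\alpha_k$ be the dual basis.

Pullback by $\iota$ identifies $H^0(J,\Omega^1_{J/K})$ with $V$ and
$H^1(J,\cO_J)$ with $V^*$. It is compatible with the sequences
\eqref{eq:alongU} for $J$ and $C$. Hence the connecting map for $J$ is the
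same as that for $C$, namely
\begin{equation}\label{eq:connecting}
\delta:V\to U^*\otimes V^*,\qquad
\delta(\omega)=\pm\sum_j\alpha_j\otimes e_j\omega.
\end{equation}
It vanishes on $W$. So $\xi$ and $\eta$ lift to sections
$\tilde\xi,\tilde\eta$ of $\Omega^U_J$. The lifts are unique up to adding
elements of $U^*$. We normalize them by requiring that their pullbacks to
the origin of $J$ be zero.

\begin{definition}
For $\sigma\in W^\perp\subset H^1(J,\cO_J)$, we set
\[
\theta(\sigma)=\tilde\xi\cdot\tilde\eta\cdot\sigma\in\cH_U^{2,1}(J),
\qquad
A(\sigma)=\int_C\iota^*\theta(\sigma)\in U^*.
\]
\end{definition}

\begin{lemma}\label{lem:theta}
The classes $\theta(\sigma)$ satisfy the following identities.
\begin{enumerate}
\item $[n]^*\theta(\sigma)=n^3\theta(\sigma)$ for all $n\in\bZ$.
\item $\sum_j\alpha_j\cdot\theta(e_j\omega)=0$ for all $\omega\in V$.
\end{enumerate}
\end{lemma}

\begin{proof}
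(1) The section $[n]^*\tilde\xi$ is a lift of $n\xi$ whose pullback to the
origin is zero, so it equals $n\tilde\xi$. The same holds for $\tilde\eta$.
Finally, $[n]$ acts on $H^1(J,\cO_J)$ by $n$.

(2) The expression is defined by the last part of Lemma~\ref{lem:pencil}.
By exactness, $\delta(\omega)$ maps to zero in $H^1(J,\Omega^U_J)$. By
\eqref{eq:connecting}, this says that $\sum_j\alpha_j\cdot e_j\omega=0$ in
$\cH^{1,1}_U(J)$. Now multiply by $\tilde\xi\cdot\tilde\eta$.
\end{proof}

\begin{lemma}[Adjoint formula, cf. \cite{CollinoPirola}]\label{lem:adjoint}
For $e\in U$ and $\sigma\in W^\perp$, one has
\[
A(\sigma)(e)=\pm\langle\sigma,\partial^{-1}e\rangle.
\]
In particular, $A:W^\perp\to U^*$ is surjective.
\end{lemma}

\begin{proof}
Push the sequence \eqref{eq:alongU} for $C$ out along $e:U^*\to K$. We get
an extension
\[
0\to\cO_C\,\epsilon\to E\to\omega_C\to0
\]
with class $e$, where $\epsilon$ denotes the generator of the subbundle.
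Split it on the members of an affine cover. In these splittings the
images of $\iota^*\tilde\xi$ and $\iota^*\tilde\eta$ have the form
$\xi+f_i\epsilon$ and $\eta+h_i\epsilon$. On overlaps,
\[
(f_j,h_j)-(f_i,h_i)=\big(\xi(v_{ij}),\eta(v_{ij})\big),
\]
where $(v_{ij})$ is a cocycle of vector fields representing $\pm e$.

The exterior product of the two sections is $\epsilon\wedge\omega_e$, where
$\omega_e=f_i\eta-h_i\xi$ is a global differential. The pairs $(f_i,h_i)$ are
local lifts of $\omega_e$ in \eqref{eq:pencil}, so
$\partial\omega_e=\pm e$. By the definition of $\int_C$, we have
$A(\sigma)(e)=\pm\langle\sigma,\omega_e\rangle$, which is the formula.

Thus, up to sign, $A$ is the transpose of the injective map
$\partial^{-1}:U\to V/W$.
\end{proof}

\section{The determinant class}

Let $p_1,\dots,p_k:J^k\to J$ be the projections.

\begin{definition}
The \defn{determinant class} of $\sigma_1,\dots,\sigma_k\in W^\perp$ is
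\[
\Theta(\sigma_1,\dots,\sigma_k)=\sum_{w\in S_k}\sgn(w)\,
p_1^*\theta(\sigma_{w(1)})\cdots p_k^*\theta(\sigma_{w(k)})
\ \in\ \cH_U^{2k,k}(J^k).
\]
\end{definition}

The factors are always multiplied in the order of the projections. The
class is multilinear and alternating in the $\sigma_i$.

By Lemma~\ref{lem:adjoint}, we can choose $\sigma_1,\dots,\sigma_k$ so that
$A(\sigma_1),\dots,A(\sigma_k)$ is a basis of $U^*$. We fix such a choice
and write $\Theta=\Theta(\sigma_1,\dots,\sigma_k)$. With $\beta$ as in
Lemma~\ref{lem:beta}, we have $\beta\Theta\in\cH^{m+k,k}(J^k)$.

\begin{proposition}\label{prop:integral}
If $\mu(a)\ne0$, then $\int_{Z_a^{\times k}}\beta\Theta\ne0$.
\end{proposition}

\begin{proof}
Let $\iota^k:C^k\to J^k$ be the product embedding. By \eqref{eq:fubini},
\begin{align*}
\int_{C^k}(\iota^k)^*\Theta
&=\pm\sum_{w\in S_k}\sgn(w)\,
A(\sigma_{w(1)})\wedge\dots\wedge A(\sigma_{w(k)})\\
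&=\pm\,k!\;A(\sigma_1)\wedge\dots\wedge A(\sigma_k).
\end{align*}
Here the sign from \eqref{eq:fubini} is the same for every $w$, since all
the factors have the same bidegree.

By Lemma~\ref{lem:theta}(1), pullback by $[n_1]\times\dots\times[n_k]$
multiplies $\Theta$ by $n_1^3\cdots n_k^3$. We expand $Z_a^{\times k}$ and
apply \eqref{eq:projection} and Lemma~\ref{lem:beta}(1) to each term. This gives
\[
\int_{Z_a^{\times k}}\beta\Theta
=\pm\,k!\,\mu(a)^k\,\beta\wedge A(\sigma_1)\wedge\dots\wedge A(\sigma_k),
\]
which is nonzero by Lemma~\ref{lem:beta}(2).
\end{proof}

So far, a single term of the alternating sum would have served equally
well. The determinant is needed in the following statement, where its size
equals the dimension of $W^\perp$.

\begin{proposition}\label{prop:socle}
Assume that $C$ is not hyperelliptic and that $k=g-2$. Then
$\alpha\cdot\Theta=0$ for every $\alpha\in U^*$.
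\end{proposition}

\begin{proof}
The $\sigma_i$ are linearly independent, so they form a basis of $W^\perp$.
Choose $\omega_1,\dots,\omega_k\in V$ whose images form the dual basis of
$V/W$. Since the determinant class is alternating, for every
$\sigma\in W^\perp$ we have
\begin{equation}\label{eq:cramer}
\Theta(\sigma_1,\dots,\sigma_{i-1},\sigma,\sigma_{i+1},\dots,\sigma_k)
=\langle\sigma,\omega_i\rangle\,\Theta.
\end{equation}

Fix $i$ and $\omega\in V$. We claim that
\begin{equation}\label{eq:relation}
\sum_j\alpha_j\cdot
\Theta(\sigma_1,\dots,\sigma_{i-1},e_j\omega,\sigma_{i+1},\dots,\sigma_k)=0.
\end{equation}
Consider the terms belonging to one permutation $w$. The argument
$e_j\omega$ occurs in the factor with index $r=w^{-1}(i)$. Moving
$\alpha_j$ next to this factor produces a sign which does not depend on
$j$. The sum over $j$ then contains the factor
$p_r^*\big(\sum_j\alpha_j\cdot\theta(e_j\omega)\big)$, which is zero by
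Lemma~\ref{lem:theta}(2). This proves the claim.

For a quadratic differential $q$, let
$\alpha_q=\sum_j\langle e_j,q\rangle\alpha_j\in U^*$ be the functional it
defines on $U$. Substituting \eqref{eq:cramer} into \eqref{eq:relation} and
using \eqref{eq:symmetric}, we obtain
\[
\alpha_{\omega\omega_i}\cdot\Theta=0.
\]
Also $\alpha_{\omega\xi}=\alpha_{\omega\eta}=0$, because $U\subset U_W$. The
forms $\xi,\eta,\omega_1,\dots,\omega_k$ span $V$. Hence
$\alpha_q\cdot\Theta=0$ for every $q$ in the image of the multiplication map
$V\otimes V\to H^0(\omega_C^2)$.

By Max Noether's theorem \cite[Ch.~III, \S2]{ACGH}, this map is surjective
for a nonhyperelliptic curve. The map $q\mapsto\alpha_q$ is surjective as
well, being the transpose of $U\subset H^1(C,T_C)$. The proposition follows.
\end{proof}

\section{Nonvanishing theorem}

\begin{theorem}\label{thm:main}
Let $C$ be a smooth projective complex curve of genus $g\ge3$, with any
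base point. Let $Z$ be the Ceresa cycle, the modified diagonal, or any
cycle $Z_a$ with $\mu(a)\ne0$.
\begin{enumerate}
\item If $C$ is very general, then $Z^{\times(g-2)}$ is not algebraically
trivial. Equivalently, $e_\alg(Z)\ge g-1$.
\item For arbitrary $C$, the cycle $Z^{\times k}$ is not rationally trivial
for $1\le k\le d(C)-2g+1$.
\end{enumerate}
\end{theorem}

For $g=3$, part (1) is Ceresa's theorem. We give two consequences before
turning to the proof.

\begin{corollary}
Let $C$ be very general of genus $g\ge3$, and let $k=g-2$. Let
$q_i:(C^3)^k\to C^3$ be the projections. Then
$Y=\sum_iq_i^*\Gamma(C)$ is a homologically trivial cycle of codimension
two whose $k$-fold self-intersection is not algebraically trivial.
\end{corollary}

\begin{proof}
The modified diagonal is homologically trivial \cite{GrossSchoen}. Its
self-intersection vanishes, since it has codimension four on a threefold.
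Therefore $Y^k=k!\,\Gamma(C)^{\times k}$.
\end{proof}

\begin{corollary}\label{cor:locus}
Let $S\subset M_g$ be an irreducible complex subvariety, $g\ge3$. Suppose
that every curve in $S$ has a base point for which $\Cer(C)^{\times k}$ is
rationally trivial. Then $\dim S\le 2g-2+k$.
\end{corollary}

\begin{proof}
The variety $S$ is defined over a countable subfield of $\bC$. A point
which is generic over that field gives a curve with $d(C)\ge\dim S$. By
part (2) of the theorem, $k\ge d(C)-2g+2$.
\end{proof}

For $k=1$ this bound is attained by the hyperelliptic locus, with a
Weierstrass point as the base point; cf. \cite{PirolaZucconi}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Example~\ref{ex:cycles}, it is enough to treat $Z=Z_a$. By
Remark~\ref{rem:descent}, we may work over any algebraically closed field
of definition $K\subset\bC$. Over $K$ we choose a pencil $W$ as in
Section~3.

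(2) Choose $K$ of finite transcendence degree so that $(C,o)$ is defined
over $K$. The image of $\ks$ has dimension $d(C)$. By
Lemma~\ref{lem:pencil}, the subspace $U_W$ has codimension
$(3g-3)-(g-2)=2g-1$ in $H^1(C,T_C)$. Their intersection thus has dimension
at least $d(C)-2g+1\ge k$. So there is a subspace $U\subset\Der K$ of
dimension $k$ which $\ks$ maps injectively into $U_W$.

By Proposition~\ref{prop:integral}, the integral of $\beta\Theta$ over
$Z_a^{\times k}$ is nonzero. Hence this cycle is not rationally trivial.

(1) Let $K$ be the algebraic closure in $\bC$ of the residue field of
$[C]$. The curve is defined over $K$, and $m=3g-3$. The statement does not
depend on the base point, so we may take $o\in C(K)$. The map $\ks$ is an
isomorphism. We set $U=\ks^{-1}(U_W)$, so that $k=g-2$.

The curve is not hyperelliptic. By Proposition~\ref{prop:socle} and
Lemma~\ref{lem:beta}(3), the class $\beta\Theta$ is annihilated by
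$\Omega^1$. By Proposition~\ref{prop:criterion}, its integral over every
algebraically trivial cycle is zero. By Proposition~\ref{prop:integral},
its integral over $Z_a^{\times(g-2)}$ is not.
\end{proof}

\section{Upper bounds}

The remarks in this section are not used in the proofs above. They describe
what remains between Theorem~\ref{thm:main} and the exact value of the
exponents.

\begin{remark}
The exponents of $\Cer(C)$ and $\Gamma(C)$ are finite by
\cite{KahnSebastian,Sebastian}. The proofs rest on Kimura's theory, and the
bounds they give are governed by the ranks of odd motives. The first motive
involved is the third exterior power of $H^1(C)$, of rank $\binom{2g}{3}$.
\end{remark}

\begin{remark}
Beilinson's conjectures predict a multiplicative filtration $F^\bullet$ on
Chow groups, with $F^1$ the homologically trivial cycles. They also predict
that $F^s=0$ for $s>m+1$ over a field of transcendence degree $m$ over
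$\bQ$; see \cite{Jannsen}. The $k$-th power of the Ceresa cycle lies in
$F^k$, and we may take $m=3g-3$. Together with Theorem~\ref{thm:main},
these conjectures would give
\[
g-1\le e_\alg\big(\Cer(C)\big)\le 3g-1
\]
for a very general curve. So the theorem gives the expected order of
growth. We have no unconditional proof of a linear upper bound.
\end{remark}

\end{document}
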